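\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbf B}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pathwise approximation of any order for equations driven by fractional Brownian motion}
\author{Claude}
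\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a pathwise approximation scheme for differential equations driven by multidimensional fractional Brownian motion with Hurst index $H>\frac14$. With $N$ steps and $O(N^{1+\delta})$ operations, for any $\delta>0$, its Wasserstein error is $O(N^{1-(\gamma+1)H})$ when the vector fields are $\gamma$-Lipschitz. For smooth vector fields the order is therefore unbounded, whereas the known schemes stop at $2H-\frac12$. No ellipticity or H\"ormander condition is imposed. The scheme rests on a sampling theorem: the signatures of fractional Brownian motion over $N$ consecutive intervals, truncated at any fixed level, can be generated jointly, with total variation error $\eps$, in $O(N(N/\eps)^\delta)$ operations. This gives both of the extensions left open by Flint and Lyons, to fractional noise and to higher levels of the signature.
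\end{abstract}

\noindent\textbf{Keywords.} Pathwise approximation, fractional Brownian motion, Wasserstein couplings, signature, cubature, recombination, rough path theory.

\section{Introduction}

Pathwise schemes of high order need the iterated integrals of the driving noise. For Brownian motion, schemes that use only increments cannot in general exceed order $\frac12$ \cite{CC}. For fractional Brownian motion with $H<\frac12$ the situation is worse. The best known order is $2H-\frac12$, which vanishes as $H\downarrow\frac14$. Moreover, the iterated integrals over different steps are dependent, so sampling them accurately one step at a time would not be enough. We show that the whole sequence of iterated integrals can be sampled at almost linear cost, and that there is consequently no barrier at any order in the Wasserstein metric.

Let $B=(B^1,\dots,B^d)$ consist of independent standard fractional Brownian motions with Hurst index $H\in(\frac14,1)$, and put $B^0_t=t$. We consider
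\begin{equation}\label{e-rde}
dy_t=\sum_{i=1}^d V_i(y_t)\,dB^i_t+V_0(y_t)\,dt,\qquad t\in[0,1],\quad y_0\in\RR^q,
\end{equation}
in the rough path sense \cite{CQ,FV}. For $H=\frac12$ this is a Stratonovich equation. The vector fields $V_0,\dots,V_d$ belong to the class $\mathrm{Lip}^\gamma$ of Stein, with $\gamma>\max(2,1/H)$.

\subsection{Pathwise approximation scheme}

Fix a level $m\ge2$. Let $\BB_{s,t}$ be the signature of $(B^0,\dots,B^d)$ over $[s,t]$, truncated at level $m$. It lies in the free nilpotent group $G=G^{(m)}(\RR^{1+d})$, and its coordinate along a word $w=(i_1,\dots,i_k)$ is
\[
\langle\BB_{s,t},w\rangle=\int_{s<t_1<\dots<t_k<t}dB^{i_1}_{t_1}\cdots dB^{i_k}_{t_k}.
\]
By self-similarity it is enough to sample these objects on intervals of unit length.

We count cost in the real number model. An operation is an arithmetic operation, a comparison, an evaluation of $\exp$, $\log$ or a square root, or a draw of a standard normal or uniform variable. An algorithm may store finitely many constants, which must not depend on its input. All precomputation is included in the cost.

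\begin{Theorem}\label{t-sample}
Let $H\in(\frac14,1)$, $d\ge1$, $m\ge2$, $r\ge1$ and $\delta>0$. There are a constant $C$ and an algorithm with the following property. Given $N\ge1$ and $\eps\in(0,1)$, it performs at most $CN(N/\eps)^\delta$ operations and returns $\tilde g_0,\dots,\tilde g_{N-1}\in G$ such that $\EE|\tilde g_j|^r\le C$ and
\[
\tv\big((\tilde g_j)_{0\le j<N},\ (\BB_{j,j+1})_{0\le j<N}\big)\le\eps .
\]
\end{Theorem}

Thus any scheme that is a function of the signatures on a uniform grid, such as the log-ODE method at any level, can be implemented outside an event of probability $\eps$. We use the step-$m$ Euler scheme. Put $h=1/N$. Let $\tilde g^h_j$ be obtained from $\tilde g_j$ by multiplying the coordinate along a word with $i$ zeros and $k$ other letters by $h^{i+kH}$. Regarding vector fields as differential operators, write $V_w=V_{i_1}\cdots V_{i_k}\mathrm{Id}$. The scheme is
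\begin{equation}\label{e-scheme}
\tilde y_0=y_0,\qquad \tilde y_{j+1}=\tilde y_j+\sum_{1\le|w|\le m}\langle\tilde g^h_j,w\rangle\,V_w(\tilde y_j).
\end{equation}

\begin{Theorem}\label{t-main}
Let $H\in(\frac14,1)$, $\gamma>\max(2,1/H)$, $V_0,\dots,V_d\in\mathrm{Lip}^\gamma$, $m=\lceil\gamma\rceil$, $r\ge1$ and $\delta>0$. There is a constant $C$ such that, for every $N\ge2$, the scheme \eqref{e-scheme} can be run with $CN^{1+\delta}$ operations and $N$ evaluations of $(V_w)_{|w|\le m}$, and its output can be coupled with $B$ so that
\begin{equation}\label{e-grid}
\Big\|\max_{0\le j\le N}|y_{jh}-\tilde y_j|\Big\|_{L^r}\le C\,h^{(\gamma+1)H-1}.
\end{equation}
Under the same coupling, the piecewise linear interpolation $\bar y$ of $(\tilde y_j)$ satisfies
\begin{equation}\label{e-path}
\Big\|\sup_{t\in[0,1]}|y_t-\bar y_t|\Big\|_{L^r}\le C\,h^H\sqrt{\log(1/h)} .
\end{equation}
\end{Theorem}

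The order in \eqref{e-grid} always exceeds $H$. For $H\le\frac12$ it therefore exceeds $2H-\frac12$ under the usual regularity assumption for well-posedness. If the vector fields are bounded with bounded derivatives of all orders, every order is attained. In that case the law of $y_1$ can be sampled to Wasserstein accuracy $\eps$ at cost $O(\eps^{-\delta})$, for every $\delta>0$.

\begin{Remark}
The bound \eqref{e-grid} also controls the weak error, uniformly over all functionals of $(y_{jh})_j$ that are $1$-Lipschitz for the maximum norm. Weak approximations of every order follow.
\end{Remark}

The sampler is defined in Section \ref{s-cub}. Its analysis follows the chain
\[
\BB\ \longleftrightarrow\ S(B^\tau)\ \longleftrightarrow\ S(X^\tau)\ \longleftrightarrow\ \tilde g,
\]
in which each arrow is a total variation coupling of $N$ signatures. Here $B^\tau$ is the piecewise linear interpolation of $B$ on a mesh $\tau$ far too fine to be simulated. The process $X$ is a linear image of a Gaussian Markov process $Z$ of dimension $O(\log^2(N/\tau))$. Conditioning on $Z$ at the integers makes the steps independent.

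We simulate $Z$ at only $n\approx(N/\eps)^{\delta/2}$ points per step. Between two such points the signature is a \emph{random polynomial} in the two endpoint states. We replace the law of this polynomial by a finitely supported law with the same moments up to a fixed degree. The polynomials are closed under concatenation of intervals, so this law can be computed by repeated doubling in polylogarithmic time. Finally, the law of a signature is smooth on the group, and this turns equality of moments into closeness in total variation. The smoothing takes place before the It\^o map is applied, which is why the vector fields may be degenerate.

\subsection{Previous research}

For Brownian motion, Gaines and Lyons \cite{GL} generate L\'evy area when $d=2$. Cruzeiro, Malliavin and Thalmaier \cite{CMT} and Davie \cite{D1,D2,D3} showed that orders above $\frac12$ can be reached by coupling. The method of \cite{D2} that reaches every order assumes a non-degenerate diffusion matrix. Zhang \cite{Zh} studied couplings of triple integrals, and Foster \cite{Fo} surveys approximations of the Brownian signature.

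For fractional noise, implementable schemes were analysed in \cite{DNT,FR,BFRS,LT}. Their strong order is at most $2H-\frac12$. This is the exact order of the Euler discretisation of the area for $H<\frac34$ \cite{NTU}. For $H>\frac12$ it cannot be improved using equidistant values of $B$ \cite{NS}. Le\'on, Liu and Tindel \cite{LLT} obtained the weak order $4H-1$, up to an arbitrarily small loss, for $H\in(\frac13,\frac12)$. See \cite{Hu} for recent work on the discretisation of Gaussian signatures. We know of no published scheme for the general equation \eqref{e-rde} with $H<\frac12$ whose pathwise order exceeds $2H-\frac12$, even in the Wasserstein sense.

Several of our tools are borrowed. Markovian approximations of fractional Brownian motion go back to Carmona and Coutin \cite{CaCo}; see \cite{BB} for fast rates. Moment matching for signatures is the cubature method of Lyons and Victoir \cite{LV}, and pruning a cubature by Carath\'eodory's theorem is the recombination of Litterer and Lyons \cite{LL}; see also \cite{KCF}. The passage from smooth test functions to total variation follows Bally, Caramellino, Poly and Rey \cite{BCP,BR}. The use of the Carbery--Wright inequality for this purpose follows Nourdin and Poly \cite{NP}. The density of the fractional signature was studied in \cite{BFO}. What we add is a cubature on endpoint polynomials that can be computed by doubling, and a smoothing estimate that is uniform enough to apply to the cubature paths themselves.

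\subsection{Connections with the Flint--Lyons scheme}

Flint and Lyons \cite{FL} couple Brownian area with Davie's Gaussian substitute at the input of the It\^o map. They obtain any order below $1-2/\gamma$ without non-degeneracy assumptions. In their Section 10 they ask for two extensions. One is to fractional Brownian motion, where the Koml\'os--Major--Tusn\'ady construction lacks independent increments. The other is to levels $m\ge3$, where they identify the non-degeneracy of the conditional laws and the lifted rough path estimates as obstacles.

Theorems \ref{t-sample} and \ref{t-main} give both extensions at once. We keep the principle of coupling at the input, but use neither their substitute nor a dyadic coupling. No lifted estimates are needed, because our coupled signatures are equal with high probability. The price is a factor $N^\delta$ in the cost, and the assumption that the drift is as regular as the other vector fields. The Brownian case is included, but our concern is with $H\ne\frac12$.

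\subsection{Optimal Wasserstein rate for the whole path}

The exponent in \eqref{e-path} is the best possible for piecewise linear output.

\begin{Proposition}
There is $c>0$ such that, for every $N$, with probability at least $\frac12$, every piecewise linear function $f$ with at most $N$ pieces satisfies $\sup_{[0,1]}|B^1-f|\ge cN^{-H}$.
\end{Proposition}
\begin{proof}
Divide $[0,1]$ into $2N$ equal intervals $[a,b]$. The second differences $B^1_a-2B^1_{(a+b)/2}+B^1_b$ are centred Gaussian with variance $(4-4^H)(4N)^{-2H}$. Choose $c$ so that each has modulus below $4cN^{-H}$ with probability at most $\frac14$. By Markov's inequality, with probability at least $\frac12$ this happens for at most $N$ of them. But $f$ is affine on at least $N+1$ of the intervals, and on those the second difference is at most $4\sup|B^1-f|$.
\end{proof}

Since $B^1$ solves an equation of the form \eqref{e-rde}, the exponent $1/H$ is optimal for the cost of sampling whole paths in this format. For $H<\frac12$ the earlier schemes give the exponent $1/(2H-\frac12)$.

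\subsection{Outline and notation of the paper}

Section \ref{s-rough} collects the facts we need from rough path theory. Section \ref{s-markov} constructs the Markov process, and Section \ref{s-cub} the cubature and the sampler. Section \ref{s-smooth} contains the smoothing estimate. Theorems \ref{t-sample} and \ref{t-main} are proved in Sections \ref{s-couple} and \ref{s-app}. Section \ref{s-end} discusses limitations, and the appendix proves a rank lemma for the signature.

\begin{Notation}
Constants $C,c$ may change from line to line. They may depend on the fixed parameters of the statement being proved, but never on $N,\eps,\tau$ or $n$. Norms on finite-dimensional spaces are Euclidean. A \emph{dyadic} mesh is a number $\tau=2^{-j}$ with $j\ge0$ an integer, and $x^\tau$ is the piecewise linear interpolation of $x$ on $\tau\mathbb Z$. The total variation distance between random variables means the distance between their laws.
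\end{Notation}

\section{Elements of rough path theory}\label{s-rough}

\subsection{Algebraic preliminaries}

Let $e_0,\dots,e_d$ be the basis of $\RR^{1+d}$, and identify $\RR^d$ with the span of $e_1,\dots,e_d$. Let $T^{(m)}$ be the tensor algebra truncated at level $m$, let $\mathfrak g\subset T^{(m)}$ be the Lie algebra generated by the $e_i$, and let $G=\exp\mathfrak g$. Put
\[
\nn=[\mathfrak g,\mathfrak g],\qquad D=\dim\nn .
\]
For an absolutely continuous path $x:[a,b]\to\RR^d$, let $S(x)=S(x)_{a,b}\in G$ be the truncated signature of $t\mapsto te_0+x_t$. Signatures multiply under concatenation (Chen's identity). We define $\ell(x)\in\nn$ by
\[
\log S(x)=(b-a)e_0+(x_b-x_a)+\ell(x).
\]
Then $\ell(x)$ is a polynomial of degree at most $m$ in the coordinates of $S(x)$.

Fix a basis of $\nn$ made of iterated brackets of the $e_i$, and identify $\nn$ with $\RR^D$. If the $l$th bracket contains $k_l$ letters other than $e_0$, then $1\le k_l\le m$. The coordinate $\ell_l(x)$ is a continuous homogeneous polynomial of degree $k_l$ in $x\in W^{1,1}$.

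For $u,v\in G$ and $a\in\RR^{1+d}$, consider the map
\begin{equation}\label{e-unip}
\nn\ni z\longmapsto\text{the $\nn$-component of }\log\big(u\otimes\exp(a+z)\otimes v\big).
\end{equation}
By the Baker--Campbell--Hausdorff formula, each level of the output is the same level of $z$ plus a function of the lower levels. Hence \eqref{e-unip} has Jacobian determinant $1$.

\subsection{The fractional Brownian rough path}

The signature $\BB$ is the limit of the signatures of piecewise linear interpolations of $B$ \cite{CQ}, \cite[Chapter 15]{FV}. We need only some positive rate of convergence.

\begin{Proposition}[Friz and Riedel \cite{FR}]\label{p-wz}
Let $0<\kappa<\min(2H-\frac12,\frac12)$. For all $m$ and $r\ge1$ there is $C$ such that $\|S(B^\tau)_{0,1}-\BB_{0,1}\|_{L^r}\le C\tau^\kappa$ for all dyadic $\tau$.
\end{Proposition}

The result of \cite{FR} concerns centred Gaussian processes. To include time, apply it to $(\zeta t,B_t)$ with $\zeta$ an independent standard normal variable; this multiplies each coordinate of the signature by a power of $\zeta$. We fix $\kappa$ from now on. For dyadic $\tau'\le\tau$ and paths on $[0,1]$, it follows that
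\begin{equation}\label{e-wz}
\|S(B^\tau)\|_{L^r}+\|\ell(B^\tau)\|_{L^r}\le C,\qquad\|\ell(B^\tau)-\ell(B^{\tau'})\|_{L^r}\le C\tau^\kappa .
\end{equation}

\subsection{RDE estimates}

Let $\Xi_{s,t}$ be the flow of \eqref{e-rde}. Let $\omega_{s,t}$ be the homogeneous $p$-variation norm, on $[s,t]$, of the rough path lift of $(t,B_t)$.

\begin{Proposition}\label{p-rde}
Under the hypotheses of Theorem \ref{t-main}, take $p\in(\max(2,1/H),\gamma)$ close enough to the left endpoint. There is a random variable $\mathcal K$, with moments of all orders, such that for $0\le s\le t\le1$, $x,x'\in\RR^q$ and $r\ge1$:
\begin{enumerate}
\item[(a)] $|\Xi_{s,t}(x)-x|\le C(\omega_{s,t}+\omega_{s,t}^p)$;
\item[(b)] $\big|\Xi_{s,t}(x)-x-\sum_{1\le|w|\le m}\langle\BB_{s,t},w\rangle V_w(x)\big|\le C\omega_{s,t}^{\gamma+1}$;
\item[(c)] $|\Xi_{s,t}(x)-\Xi_{s,t}(x')|\le\mathcal K|x-x'|$;
\item[(d)] $\|\omega_{s,t}\|_{L^r}\le C\sqrt r\,(t-s)^H$, with $C$ independent of $r$.
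\end{enumerate}
\end{Proposition}
\begin{proof}
Parts (a) and (b) are \cite[Theorem 10.14 and Corollary 10.15]{FV}. By Young pairing \cite[Section 9.4]{FV}, $\omega_{s,t}$ is at most a constant times the sum of $t-s$ and the $p$-variation norm of the lift of $B$. Scaling and the Fernique estimate \cite[Theorem 15.33]{FV} then give (d).

For (c), divide $[0,1]$ greedily into $\mathcal N$ intervals on which the lift of $B$ has $p$-variation at most $1$. On each of them the flow is $C$-Lipschitz \cite[Theorem 10.26]{FV}, so we may take $\mathcal K=C^{\mathcal N}$. Cass, Litterer and Lyons \cite{CLL} proved that $\mathcal N$ has exponential moments of all orders when $H>\frac14$.
\end{proof}

\section{Markovian approximation of fractional noise}\label{s-markov}

Let $Y$ be the stationary $\RR^d$-valued solution of
\begin{equation}\label{e-matern}
d\dot Y_t=-(Y_t+2\dot Y_t)\,dt+2\,dW_t,\qquad\text{that is,}\qquad Y_t=2\int_{-\infty}^t(t-u)e^{-(t-u)}\,dW_u,
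\end{equation}
where $W$ is a two-sided Brownian motion. Each coordinate has covariance $(1+|t|)e^{-|t|}$ and spectral density $\frac2\pi(1+\omega^2)^{-2}$. The \emph{state} $(Y_t,\dot Y_t)$ is a Markov process with standard normal marginals. In each coordinate its transition over time $t>0$ is Gaussian, with mean matrix and covariance
\[
A_t=e^{-t}\begin{pmatrix}1+t&t\\-t&1-t\end{pmatrix},\qquad I-A_tA_t^{\top}>0 .
\]

Put $c_H=\Gamma(2H+1)\sin(\pi H)/(2\pi)$, so that the increments of $B^1$ have spectral density $c_H|\omega|^{-1-2H}$. Put
\[
\varphi(u)=\frac{e^{(3-2H)u}}{(1+e^{2u})^2},\qquad I_H=\int_\RR\varphi(u)\,du,\qquad a_H=\frac{\pi c_H}{2I_H}.
\]
Given $N$ and a dyadic $\tau$ with $J:=N/\tau\ge3$, set
\[
\eta=\frac1{\log J},\qquad K=\Big\lceil\frac{3\log^2J}{\min(H,1-H)}\Big\rceil,\qquad\sigma=(a_H\eta)^{1/2}.
\]
Let $Y^k$ be independent copies of $Y$, and define
\begin{equation}\label{e-model}
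X_t=\sigma\sum_{|k|\le K}e^{-Hk\eta}\,Y^k_{e^{k\eta}t}.
\end{equation}
Let $Z_t\in\RR^L$ collect the states of the $Y^k$ at the times $e^{k\eta}t$. Then $Z$ is a stationary Gaussian Markov process with explicit transitions. We have $L=2d(2K+1)\le C\log^2J$, and $X_t=\Pi Z_t$ for a matrix $\Pi$. We call this the \emph{model for $(N,\tau)$}.

\begin{Proposition}\label{p-model}
For $J\ge J_0(H,d)$, the law of the increments of $X$ on $\tau\mathbb Z\cap[0,N]$ has a density $\varrho$ with respect to the law of the increments of $B$, and $\|\varrho-1\|_{L^2}\le CJ^{-2}$.
\end{Proposition}
\begin{proof}
We first compare covariances in one coordinate. Let $b_0,\dots,b_J$ be real numbers with sum zero, and put $\hat b(\omega)=\sum_jb_je^{i\omega j\tau}$. Then
\[
v_B:=\Var\Big(\sum_jb_jB_{j\tau}\Big)=c_H\int_\RR|\hat b(\omega)|^2|\omega|^{-1-2H}d\omega\ \ge\ c\,\tau^{2H}|b|^2,
\]
where we restricted the integral to $|\omega|\le\pi/\tau$ and used Parseval's identity.

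The spectral densities of the terms in \eqref{e-model}, summed over all $k\in\mathbb Z$, equal
\[
c_H|\omega|^{-1-2H}\cdot\frac\eta{I_H}\sum_{k\in\mathbb Z}\varphi(k\eta-\log|\omega|).
\]
On the strip $|\operatorname{Im}u|\le1$ the function $\varphi$ is holomorphic and bounded by $Ce^{-|\operatorname{Re}u|}$. Its Fourier transform is therefore $O(e^{-|\cdot|})$. By Poisson summation the second factor above is $1+O(e^{-2\pi/\eta})=1+O(J^{-6})$, uniformly in $\omega$.

Since $\Var(Y_t-Y_0)\le\min(4,t^2)$, the terms with $|k|>K$ contribute to the variance at most
\[
(J+1)|b|^2\,\sigma^2\sum_{|k|>K}e^{-2Hk\eta}\min(4,N^2e^{2k\eta})\le CJN^2J^{-6}|b|^2\le CJ^{-3}v_B .
\]
Thus $\Var(\sum_jb_jX_{j\tau})=(1+O(J^{-3}))v_B$, uniformly in $b$.

Diagonalise the two covariance matrices, of size $dJ$, simultaneously. The ratios of the eigenvalues are $1+\theta_i$ with $|\theta_i|\le CJ^{-3}$. Hence $\|\varrho\|_{L^2}^2=\prod_i(1-\theta_i^2)^{-1/2}\le1+CJ^{-5}$, and the claim follows.
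\end{proof}

We enlarge $J_0$ so that $\sigma\le1$. By the Cauchy--Schwarz inequality, the estimates \eqref{e-wz} hold with $X$ in place of $B$, for all dyadic meshes no finer than that of the model. The constants do not depend on the model.

\section{Cubature for Markov bridges}\label{s-cub}

Fix the model for $(N,\tau)$. For $j\ge0$ put $t_j=2^j\tau$ and $\TT_j=\{0,\tau,\dots,t_j\}$. Functions on $\TT_j$ are extended by linear interpolation. Define the linear map
\[
\Phi_j(z,z')=\big(\EE[Z_t\mid Z_0=z,\ Z_{t_j}=z']\big)_{t\in\TT_j},\qquad z,z'\in\RR^L .
\]
A \emph{loop} on $\TT_j$ is a function $u:\TT_j\to\RR^L$ that vanishes at both ends. The bridge $U_j=Z-\Phi_j(Z_0,Z_{t_j})$ is a random loop, independent of $(Z_0,Z_{t_j})$. To every loop $u$ we attach its \emph{endpoint polynomial}
\[
P_u(z,z')=S\big(\Pi(\Phi_j(z,z')+u)\big).
\]
It belongs to the vector space $\Pp$ of polynomial maps $\RR^L\times\RR^L\to T^{(m)}$ whose $k$th level has degree at most $k$. The point is that $\dim\Pp\le CL^m$, however many points $\TT_j$ has.

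Given $Z_0=z$ and $Z_{t_{j+1}}=z'$, the midpoint $Z_{t_j}$ has the law of
\[
w_j(z,z',\zeta)=\Phi_{j+1}(z,z')_{t_j}+\Gamma_j\zeta,
\]
where $\zeta$ is standard normal in $\RR^L$. The matrix $\Gamma_j$ and the linear map $w_j$ are computed from the matrices $A_t$ by Gaussian conditioning. Define $\Psi_j:\Pp\times\Pp\times\RR^L\to\Pp$ by
\[
\Psi_j(P,P',\zeta)(z,z')=P\big(z,w_j(z,z',\zeta)\big)\otimes P'\big(w_j(z,z',\zeta),z'\big).
\]
This map is linear in $P$, linear in $P'$, and polynomial of degree at most $m$ in $\zeta$. It can be evaluated in $L^C$ operations.

\begin{Lemma}\label{l-double}
If $u,u'$ are loops on $\TT_j$ and $\zeta\in\RR^L$, then $\Psi_j(P_u,P_{u'},\zeta)=P_{u''}$ for a loop $u''$ on $\TT_{j+1}$. If $u,u'$ are copies of $U_j$, $\zeta$ is standard normal, and the three are independent, then $u''$ has the law of $U_{j+1}$.
\end{Lemma}
\begin{proof}
Put $\bar w=w_j(z,z',0)$. By the Markov and tower properties, $\Phi_{j+1}(z,z')$ is the concatenation of $\Phi_j(z,\bar w)$ and $\Phi_j(\bar w,z')$. Let $u''$ be the concatenation of $u+\Phi_j(0,\Gamma_j\zeta)$ and $u'+\Phi_j(\Gamma_j\zeta,0)$. With $w=\bar w+\Gamma_j\zeta$, the path $\Phi_{j+1}(z,z')+u''$ is then the concatenation of $\Phi_j(z,w)+u$ and $\Phi_j(w,z')+u'$. Chen's identity gives the first claim. The second is the Markov property at time $t_j$.
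\end{proof}

\begin{Proposition}\label{p-table}
For every integer $Q\ge1$ there is $C$ with the following property. In $(j+1)L^C$ operations one can compute a probability measure $\nu_j$ on $\Pp$, with at most $L^C$ atoms, each of the form $P_u$ for a loop $u$ on $\TT_j$, such that
\[
\int f\,d\nu_j=\EE f(P_{U_j})\quad\text{for every polynomial $f$ on $\Pp$ of degree at most $Q$.}
\]
\end{Proposition}
\begin{proof}
We use recombination. Suppose we are given a finitely supported probability measure and $k$ test functions, including the constant $1$. While there are more than $k$ atoms, Gaussian elimination gives a non-zero signed measure on them that annihilates the test functions. Adding a suitable multiple of it removes an atom and keeps the weights non-negative. We end with at most $k$ of the original atoms and the same integrals. The cost is polynomial in $k$ and the initial number of atoms.

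First construct a measure $\lambda$ on $\RR^L$, with at most $L^C$ atoms, that has the standard normal moments up to degree $mQ$. To do so, add one coordinate at a time using a fixed Gauss--Hermite rule, and recombine after each addition with respect to the monomials of degree at most $mQ$.

The only loop on $\TT_0$ is zero, so let $\nu_0$ be the point mass at the polynomial $\exp(\tau e_0+\Pi(z'-z))$. Given $\nu_j$, push $\nu_j\otimes\nu_j\otimes\lambda$ forward by $\Psi_j$. Recombine the result with respect to the monomials of degree at most $Q$ on $\Pp$, and call it $\nu_{j+1}$. There are at most $CL^{mQ}$ such monomials, so the number of atoms and the cost of a stage are bounded by $L^C$, uniformly in $j$.

If $f$ has degree at most $Q$, then $f\circ\Psi_j$ has degree at most $Q$ in each of its first two arguments, and at most $mQ$ in the third. Fubini's theorem and Lemma \ref{l-double} complete the induction.
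\end{proof}

\begin{Definition}[The sampler]\label{d-sampler}
Let $n\le1/\tau$ be a power of two and let $M\ge2$ be even.
\begin{enumerate}
\item Compute the measure $\nu=\nu_j$ with $t_j=1/n$ and $Q=mM$.
\item Simulate $Z_{i/n}$ for $0\le i\le Nn$.
\item Draw independent polynomials $P_0,\dots,P_{Nn-1}$ from $\nu$, independently of $Z$.
\item For $0\le k<N$ return the ordered product
\[
\tilde g_k=\bigotimes_{i=kn}^{(k+1)n-1}P_i\big(Z_{i/n},Z_{(i+1)/n}\big).
\]
\end{enumerate}
\end{Definition}

For fixed $M$ the total cost is at most $CNn(\log J)^C$.

Each atom of $\nu$ comes from a loop, which the algorithm never stores. Inserting these loops shows that $\tilde g_k=S(\tilde X)_{k,k+1}$ for a piecewise linear path $\tilde X$. To describe it, let $\Yy$ be the $\sigma$-algebra generated by the $Z_{i/n}$. Then
\begin{equation}\label{e-hidden}
X^\tau=(\EE[X\mid\Yy])^\tau+\Pi U,\qquad\tilde X=(\EE[X\mid\Yy])^\tau+\Pi\tilde U .
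\end{equation}
Here $U$ is a concatenation of independent bridges, $\tilde U$ is a concatenation of independent cubature loops, and both are independent of $\Yy$.

\section{Smoothing estimates for the log-signature}\label{s-smooth}

Fix an even integer $M\ge2$. Put $A=2mD$, and let $R$ be a power of two with $R\ge2AM$. We divide $[0,1]$ into $R$ equal blocks and find Gaussian variables in each block that move the log-signature in every direction of $\nn$. One block would give only a small power in the estimates below. Using $R$ independent blocks raises that power as far as we need.

\begin{Lemma}\label{l-directions}
There are a power of two $n_0\ge R$, an integer $D'$, and a linear map $x\mapsto\phi_x$ from $\RR^{D'}$ to the $C^1$ paths in $\RR^d$ that vanish outside $(0,1/R)$, with these properties.
\begin{enumerate}
\item[(a)] The map $x\mapsto\ell(\phi_x|_{[0,1/R]})$ has rank $D$ at some point.
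\item[(b)] There is a standard normal vector $\xi=(\xi^0,\dots,\xi^{R-1})\in(\RR^{D'})^R$ which is a linear function of the states of $Y$ at the times $i/n_0\in[0,1]$, is independent of the states at times $0$ and $1$, and satisfies
\[
\EE[Y_t\mid\xi]=\phi_{\xi}(t):=\sum_{i=0}^{R-1}\phi_{\xi^i}(t-i/R).
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma \ref{l-rank} there is a finite-dimensional space $E$ of smooth paths, compactly supported in $(0,1/R)$, on which $\ell$ has rank $D$ at some point. For $\psi\in E$ put
\[
I(\psi)=\tfrac12\int\langle(\partial+1)^2\psi,dW\rangle .
\]
By \eqref{e-matern}, $I(\psi)$ is a linear functional of the states of $Y$ on $[0,1/R]$, and
\[
\EE[I(\psi)Y_t]=\psi(t),\qquad\EE[I(\psi)\dot Y_t]=\dot\psi(t).
\]
For a power of two $n\ge R$, let $I_n(\psi)$ be the conditional expectation of $I(\psi)$ given the states at the times $i/n\in[0,1/R]$. Put $\psi_n(t)=\EE[I_n(\psi)Y_t]$.

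The variable $I_n(\psi)$ is uncorrelated with the states at $0$ and $1/R$. By the Markov property it is independent of all states outside $(0,1/R)$, so $\psi_n$ vanishes there. By martingale convergence $I_n(\psi)\to I(\psi)$ in $L^2$, and so $\psi_n\to\psi$ in $C^1$. Hence $\psi\mapsto\ell(\psi_{n_0})$ has rank $D$ somewhere on $E$, for some large $n_0$.

Let the entries of $\xi^0$ be an orthonormal basis of $I_{n_0}(E)$, and put $\phi_x(t)=\EE[\langle x,\xi^0\rangle Y_t]$. The range of $\phi$ is $\{\psi_{n_0}:\psi\in E\}$, which gives (a). Let $\xi^i$ be the time translate of $\xi^0$ by $i/R$. It is determined by the states on the $i$th block and is independent of the states outside the interior of that block. This gives (b).
\end{proof}

For a polynomial map $P$ with values in $\RR^D$, let $\Delta_P=\det(P'P'^\top)$, where $P'$ is the Jacobian matrix. For a polynomial in standard normal variables, let $\|\cdot\|_2$ be its Gaussian $L^2$ norm. On polynomials of bounded degree in boundedly many variables, this is equivalent to the largest modulus of a coefficient.

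Let $\Delta^\tau$ be the determinant $\Delta_P$ for $P(x)=\ell(\phi^\tau_x|_{[0,1/R]})$. Since $\phi_x^\tau\to\phi_x$ in $W^{1,1}$ as $\tau\to0$, there is $\tau_0\le1/n_0$ such that
\begin{equation}\label{e-top}
\|\Delta^\tau\|_2\ge c\qquad\text{for all dyadic }\tau\le\tau_0 .
\end{equation}

\begin{Definition}
Let $0<\sigma\le1$. A random path on $[0,1]$ is \emph{$\sigma$-regular} if it has the law of $\sigma\phi^\tau_\xi+y$, where $\tau\le\tau_0$ is dyadic, $\xi$ is standard normal, and $y$ is a random Lipschitz path independent of $\xi$.
\end{Definition}

Nothing is assumed about the law of $y$, which may be discrete. For random vectors in $\RR^D$ put
\[
d_M(F,F')=\sup\big\{|\EE f(F)-\EE f(F')|:\ \|\partial^\alpha f\|_\infty\le1\text{ for }|\alpha|\le M\big\}.
\]

\begin{Proposition}\label{p-smooth}
Let $F=\ell(x)$ and $F'=\ell(x')$, where $x$ and $x'$ are $\sigma$-regular. For every $\Lambda\ge\sigma^{-2A}$,
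\[
\tv(F,F')\le C\Lambda^{-M}\big(1+\EE|F|^M+\EE|F'|^M\big)+C\Lambda^{(4D+2)M}d_M(F,F'),
\]
where $C$ depends only on $d,m$ and $M$.
\end{Proposition}
\begin{proof}
Write $x=\sigma\phi_\xi^\tau+y$. Given $y$, the variable $F=P(\xi)$ is a polynomial of degree at most $m$ in $\xi$.

\emph{Step 1: the determinant is rarely small.} Fix $y$, and let $P_i(\xi^i)$ be the value of $\ell$ on the restriction of $x$ to the $i$th block. The increment of $x$ over a block does not depend on $\xi$. By Chen's identity and \eqref{e-unip}, the Jacobian matrix of $P$ in the variables $\xi^i$ is $P_i'$ multiplied on the left by a matrix of determinant $1$. The matrix $P'P'^\top$ is the sum over $i$ of the corresponding non-negative matrices. Hence
\[
\Delta_P(\xi)\ge\max_i\Delta_{P_i}(\xi^i).
\]

The $l$th coordinate of $P_i$ has degree at most $k_l$. Its homogeneous part of degree $k_l$ is $\sigma^{k_l}\ell_l(\phi^\tau_{\xi^i})$, which does not involve $y$. So $\Delta_{P_i}$ has degree at most $2\sum_l(k_l-1)\le A$, and its homogeneous part of degree $2\sum_l(k_l-1)$ is $\sigma^{2\sum_lk_l}\Delta^\tau$. By \eqref{e-top}, $\|\Delta_{P_i}\|_2\ge c\sigma^A$, whatever $y$ is.

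The Carbery--Wright inequality \cite[Theorem 8]{CW} states that a non-zero polynomial $f$ of degree at most $A$ in standard normal variables satisfies $\PP(|f|\le t\|f\|_2)\le CAt^{1/A}$. The $\xi^i$ are independent, $\sigma^{-A}\le\Lambda^{1/2}$ and $R\ge2AM$. Therefore
\begin{equation}\label{e-small}
\PP(\Delta_P\le2/\Lambda\mid y)\le C(\Lambda^{-1}\sigma^{-A})^{R/A}\le C\Lambda^{-M}.
\end{equation}

\emph{Step 2: a smooth part of the law.} Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define a measure $\mu$, dominated by the law of $F$, by
\[
\mu(f)=\EE\big[f(F)\,\chi(\Lambda\Delta_P)\,\mathbf 1_{\{\|P\|_2\le\Lambda\}}\big].
\]
Since $\|P\|_2^2=\EE[|F|^2\mid y]$, the Markov and Jensen inequalities and \eqref{e-small} give
\begin{equation}\label{e-defect}
1-\mu(\RR^D)\le C\Lambda^{-M}(1+\EE|F|^M).
\end{equation}
We claim that
\begin{equation}\label{e-ibp}
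|\mu(\partial^\alpha f)|\le C\Lambda^{(4D+1)M}\|f\|_\infty\qquad\text{for }|\alpha|=M,\ f\in C_c^\infty(\RR^D).
\end{equation}

Fix $y$ with $\|P\|_2\le\Lambda$, and put $\Theta=\Lambda\Delta_P$. Let $w_l$ be the $l$th column of $\Lambda P'^\top\operatorname{adj}(P'P'^\top)$. The polynomials $w_l$ and $\Theta$ have coefficients $O(\Lambda^{2D})$ and $O(\Lambda^{2D+1})$ respectively. Moreover, $P'w_l/\Theta$ is the $l$th unit vector. If $\Upsilon$ is smooth, is supported in $\{\Theta\ge1\}$, and grows polynomially together with its derivatives, then Gaussian integration by parts gives
\[
\EE_\xi\big[(\partial_lf)(P)\,\Upsilon\big]=\EE_\xi\big[f(P)\big(\langle\xi,\Upsilon w_l/\Theta\rangle-\operatorname{div}(\Upsilon w_l/\Theta)\big)\big].
\]
Suppose $\Upsilon=\pi(\xi)\Theta^{-j}\chi^{(k)}(\Theta)$, where $\pi$ is a polynomial with coefficients $O(b)$. Then the new weight is a sum of boundedly many terms of the same form, with coefficients $O(b\Lambda^{4D+1})$. Each such term is bounded by a constant times the modulus of its polynomial factor. Starting from $\Upsilon=\chi(\Theta)$ and iterating $M$ times proves \eqref{e-ibp}.

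\emph{Step 3: mollification.} Take $\theta\in C_c^\infty(\RR^D)$ with integral $1$ and with vanishing moments of orders $1,\dots,M-1$. For $f\in C_c^\infty$ with $|f|\le1$, put $f_\rho(z)=\int f(z+\rho v)\theta(v)\,dv$, where $\rho=\Lambda^{-(4D+2)}$. Taylor's formula gives
\[
f_\rho(z)-f(z)=\rho^M\sum_{|\alpha|=M}\frac M{\alpha!}\int\!\!\int_0^1(1-t)^{M-1}\,\partial^\alpha f(z+t\rho v)\,v^\alpha\theta(v)\,dt\,dv .
\]
Applying \eqref{e-ibp} to translates of $f$, we get $|\mu(f_\rho-f)|\le C\Lambda^{-M}$. Since $|f_\rho|\le C$, the bound \eqref{e-defect} yields
\[
|\EE f(F)-\EE f_\rho(F)|\le C\Lambda^{-M}(1+\EE|F|^M).
\]
The same holds for $F'$. Finally, the derivatives of $f_\rho$ up to order $M$ are $O(\rho^{-M})$, so $|\EE f_\rho(F)-\EE f_\rho(F')|\le C\rho^{-M}d_M(F,F')$. Take the supremum over $f$.
\end{proof}

The exponent $4D+2$ does not depend on $M$. This is what allows any order to be reached.

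\section{Total variation coupling of signatures}\label{s-couple}

Put $\beta=\kappa/(4D+3)$. We apply Lemma \ref{l-directions} to the term $Y^0$ of \eqref{e-model}. The resulting vector $\xi$ is independent of $(Z_0,Z_1)$, and $\EE[X\mid\xi]=\sigma\phi_\xi$.

\begin{Lemma}\label{l-one}
Consider the model for $(N,\tau)$, with $J\ge J_0$. Let each of $x,x'$ be either $X^{\tau'}$ for a dyadic $\tau'\in[\tau,\tau_0]$, or the path $\tilde X$ of the sampler with $n\ge n_0$ and $\tau\le\tau_0$. Then, conditionally on $(Z_0,Z_1)$, the restrictions of $x$ and $x'$ to $[0,1]$ are $\sigma$-regular. Moreover,
\[
\tv\big((S(x)_{j,j+1})_{j<N},(S(x')_{j,j+1})_{j<N}\big)\le N\,\EE\,\tv(F,F'\mid Z_0,Z_1),
\]
where $F=\ell(x|_{[0,1]})$, $F'=\ell(x'|_{[0,1]})$, and the last distance is between conditional laws.
\end{Lemma}
\begin{proof}
The Gaussian family formed by $Z_0$, $Z_1$ and $X-\sigma\phi_\xi$ is uncorrelated with $\xi$, hence independent of it. This proves that $X^{\tau'}$ is conditionally regular. If $n\ge n_0$, then $\xi$ is $\Yy$-measurable. So the family formed by $Z_0$, $Z_1$ and $\EE[X\mid\Yy]-\sigma\phi_\xi$ is also independent of $\xi$. Since $\tilde U$ is independent of $\Yy$, formula \eqref{e-hidden} shows that $\tilde X$ is conditionally regular.

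Now condition on $Z_0,\dots,Z_N$. For either path, the pieces on the intervals $[j,j+1]$ become independent, and the law of the $j$th piece depends only on $(Z_j,Z_{j+1})$. The first level of its signature is $e_0+\Pi(Z_{j+1}-Z_j)$ for both paths. The total variation distance between product measures is at most the sum of the distances between their factors. Stationarity finishes the proof.
\end{proof}

We first compare the sampler with the model.

\begin{Proposition}\label{p-cubature}
Suppose $J\ge J_0$, $\tau\le\tau_0$, $n_0\le n\le1/\tau$ and $n^\beta\ge\sigma^{-2A}$. Then $\EE|\tilde g_j|^M\le C$ and
\[
\tv\big((\tilde g_j)_{j<N},(S(X^\tau)_{j,j+1})_{j<N}\big)\le CNn^{-\beta M}.
\]
\end{Proposition}
\begin{proof}
Work on $[0,1]$, and put $F=\ell(X^\tau)$ and $F'=\ell(\tilde X)$. Given $\Yy$, each of $S(X^\tau)$ and $S(\tilde X)$ is the same multilinear function of $n$ independent elements of $\Pp$. These have the law of the endpoint polynomial of a bridge in the first case, and the law $\nu$ in the second.

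Replace the factors one at a time and use Proposition \ref{p-table}. It follows that the two signatures have the same conditional moments up to degree $mM$. Hence $F$ and $F'$ have the same conditional moments up to degree $M$. As $M$ is even, \eqref{e-wz} for $X$ gives $\EE|\tilde g_j|^M\le C$ and $\EE|F'|^M=\EE|F|^M\le C$.

Let $F_0=\ell(X^{1/n})$, which is $\Yy$-measurable. Expand a test function about $F_0$ to degree $M-1$. The Taylor polynomial has the same conditional mean at $F$ and at $F'$, and so does $|\cdot-F_0|^M$. Therefore
\[
d_M(F,F'\mid Z_0,Z_1)\le C\,\EE\big[|F-F_0|^M\mid Z_0,Z_1\big].
\]
By \eqref{e-wz} for $X$, the right side has mean at most $Cn^{-\kappa M}$. Apply Proposition \ref{p-smooth} conditionally with $\Lambda=n^\beta$, and take expectations:
\[
\EE\,\tv(F,F'\mid Z_0,Z_1)\le Cn^{-\beta M}+Cn^{(4D+2)\beta M-\kappa M}\le Cn^{-\beta M}.
\]
Lemma \ref{l-one} completes the proof.
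\end{proof}

The same estimates show that piecewise linear signatures converge in total variation.

\begin{Proposition}\label{p-limit}
There is $\tau_1>0$ such that, for all $N$ and all dyadic $\tau\le\min(\tau_1,1/N)$,
\[
\tv\big((S(B^\tau)_{j,j+1})_{j<N},(\BB_{j,j+1})_{j<N}\big)\le CN\tau^\beta .
\]
\end{Proposition}
\begin{proof}
Let $\mu_\tau$ be the law of the first sequence. Use the model for $(N,\tau/2)$, and Section \ref{s-smooth} with $M=2$. Here $J\le2\tau^{-2}$, so $\sigma^{-2}\le C\log(1/\tau)$. Thus $\Lambda=\tau^{-\beta/2}$ is admissible in Proposition \ref{p-smooth} when $\tau_1$ is small.

For $F=\ell(X^\tau)$ and $F'=\ell(X^{\tau/2})$, the estimates \eqref{e-wz} for $X$ give
\[
\EE\,d_2(F,F'\mid Z_0,Z_1)\le C\,\EE|F-F'|\le C\tau^\kappa .
\]
Proposition \ref{p-model}, Lemma \ref{l-one} and Proposition \ref{p-smooth} now yield
\[
\tv(\mu_\tau,\mu_{\tau/2})\le CJ^{-2}+CN\big(\tau^\beta+\tau^{\kappa-(4D+2)\beta}\big)\le CN\tau^\beta .
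\]
Sum this over the meshes $\tau,\tau/2,\tau/4,\dots$. The laws converge in total variation, at the stated rate. By Proposition \ref{p-wz} their limit is the law of $(\BB_{j,j+1})_{j<N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sample}]
We may assume $\delta\le1$. Fix an even integer $M\ge\max(r,4/(\beta\delta))$. Put $T=\max(N/\eps,T_0)$, where $T_0$ is a large constant. Run the sampler with the powers of two $n$ and $1/\tau$ determined by
\[
T^{\delta/2}\le n<2T^{\delta/2},\qquad T^{2/\beta}\le1/\tau<2T^{2/\beta}.
\]
Then $\log J\le C\log T$, so the cost is at most $CNn(\log T)^C\le CN(N/\eps)^\delta$.

Also $\sigma^{-2A}\le C(\log T)^A$. So for $T_0$ large, the hypotheses of Propositions \ref{p-model}, \ref{p-cubature} and \ref{p-limit} all hold. Together they give the moment bound, and bound the total variation error by
\[
C\big(J^{-2}+Nn^{-\beta M}+N\tau^\beta\big)\le CNT^{-2}\le C\eps/T_0 .
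\]
This is at most $\eps$ once $T_0\ge C$.
\end{proof}

\section{Application to coupling RDE solutions}\label{s-app}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $\hat y_j$ be given by \eqref{e-scheme} with the true signatures $\BB_{jh,(j+1)h}$ in place of $\tilde g^h_j$. Put $\omega_i=\omega_{ih,(i+1)h}$. We have the telescoping sum
\[
y_{jh}-\hat y_j=\sum_{i<j}\Big(\Xi_{(i+1)h,jh}\big(\Xi_{ih,(i+1)h}(\hat y_i)\big)-\Xi_{(i+1)h,jh}(\hat y_{i+1})\Big).
\]
Parts (b) and (c) of Proposition \ref{p-rde} give $\max_j|y_{jh}-\hat y_j|\le C\mathcal K\sum_i\omega_i^{\gamma+1}$. By part (d) and the Cauchy--Schwarz inequality, the right side has $L^r$ norm at most $Ch^{(\gamma+1)H-1}$.

Apply Theorem \ref{t-sample} with moment order $2r$, with $\eps=h^{2r(\gamma+1)H}$, and with $\delta/(1+2r(\gamma+1)H)$ in place of $\delta$. The cost is at most $CN^{1+\delta}$. By self-similarity, $(\tilde g_j^h)_j$ is within $\eps$ in total variation of $(\BB_{jh,(j+1)h})_j$. Take a maximal coupling of these two sequences, and then draw $B$ from its conditional law given the second. Outside an event $\mathcal E$ of probability at most $\eps$, we have $\tilde y_j=\hat y_j$ for every $j$.

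The fields $V_w$ with $|w|\le m$ are bounded. So, in all cases, Proposition \ref{p-rde}(a) gives
\[
\max_j|y_{jh}-\tilde y_j|\le C\sum_j|\tilde g_j|+C(\omega_{0,1}+\omega_{0,1}^p).
\]
The right side has $L^{2r}$ norm at most $CN$. The event $\mathcal E$ therefore contributes at most $CN\eps^{1/(2r)}=Ch^{(\gamma+1)H-1}$ to the $L^r$ error. This proves \eqref{e-grid}.

For \eqref{e-path}, Proposition \ref{p-rde}(a) gives
\[
\sup_t|y_t-\bar y_t|\le\max_j|y_{jh}-\tilde y_j|+C\max_i(\omega_i+\omega_i^p).
\]
By part (d), the variables $h^{-H}\omega_i$ are uniformly sub-Gaussian. Hence the last term has $L^r$ norm at most $Ch^H\sqrt{\log N}$. The first term is smaller, because $\gamma H>1$.
\end{proof}

\section{Concluding remarks}\label{s-end}

\subsection{Size of the constants}

Our results concern rates in the real number model. The degree $M$ required by the proof is large, and the cubature table, although polylogarithmic in $N/\eps$, is then very large. We make no claim that the sampler is practical with these parameters, and we have not analysed rounding errors. The table does not depend on the vector fields, so it can be reused for every equation and every sample. The sampler also runs forward in time, and needs only polylogarithmic working memory.

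\subsection{Adaptive refinement}

The grid in Theorem \ref{t-sample} is fixed in advance. Step size control with rejected steps would require the signatures on the two halves of an interval to be sampled conditionally on their product. Our argument does not provide this. We also do not know whether the factor $(N/\eps)^\delta$ in the worst-case cost can be replaced by a power of $\log(N/\eps)$.

\appendix
\section{Appendix: The rank of the signature map}

The following is a form of the strong accessibility theorem of Sussmann and Jurdjevic \cite{SJ}. We give a direct proof.

\begin{Lemma}\label{l-rank}
For every $b>0$ there is a finite-dimensional subspace $E$ of $C_c^\infty((0,b);\RR^d)$ such that the restriction of $\ell$ to $E$ has rank $D$ at some point.
\end{Lemma}
\begin{proof}
Write $\Ad_gv=g\otimes v\otimes g^{-1}$. For a piecewise linear path $x$ on $[0,t_0]$, put $g_t=S(x)_{0,t}$ and
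\[
\mathfrak s(x)=\operatorname{span}\{\Ad_{g_t}e_i-e_i:\ 0\le t\le t_0,\ 1\le i\le d\}\subset\nn .
\]

We claim that if $\mathfrak s(x)\ne\nn$, then an arbitrarily short extension of $x$ enlarges $\mathfrak s(x)$. Suppose not, and let $\theta\ne0$ be a linear form on $\nn$ that vanishes on $\mathfrak s(x)$. Extend the space-time path by segments with velocities $v_1,\dots,v_k\in e_0+\RR^d$ and small durations $t_1,\dots,t_k\ge0$. Then
\[
\theta\big(\Ad_{g_{t_0}}e^{t_1\ad v_1}\cdots e^{t_k\ad v_k}e_i-e_i\big)=0,\qquad1\le i\le d .
\]
The left side is a polynomial in the durations. Its coefficient of $t_1\cdots t_k$ shows that $\theta\circ\Ad_{g_{t_0}}$ vanishes on $[v_1,[\dots,[v_k,e_i]]]$. These brackets span $\nn$, since the admissible velocities span $\RR^{1+d}$ and, by antisymmetry, the last letter of a nested bracket may be taken different from $e_0$. As $\Ad_{g_{t_0}}$ is a bijection of $\nn$, we get $\theta=0$. This contradiction proves the claim.

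Start from the origin, make at most $D$ short extensions, and return to the origin along a straight line. This gives a path $x$ on $[0,b]$, vanishing at both ends, with $\mathfrak s(x)=\nn$. For $\psi\in W^{1,1}$ vanishing at both ends, variation of constants gives
\[
\frac d{d\eps}\Big|_{\eps=0}S(x+\eps\psi)\otimes S(x)^{-1}=\int_0^b\big(\Ad_{g_t}\dot\psi_t-\dot\psi_t\big)\,dt .
\]
Suppose a linear form $\theta$ on $\nn$ annihilates all these vectors. Since $\dot\psi$ is an arbitrary integrable function with mean zero, each function $t\mapsto\theta(\Ad_{g_t}e_i-e_i)$ is constant. It vanishes at $t=0$, so $\theta$ vanishes on $\mathfrak s(x)=\nn$. The vectors therefore span $\nn$.

The left side of the last display is a linear function of the derivative of $\ell$ at $x$ in the direction $\psi$. So there are directions $\psi_1,\dots,\psi_D$ in which these derivatives are linearly independent. This property survives small $W^{1,1}$ perturbations of $x,\psi_1,\dots,\psi_D$. We may thus take all these paths in $C_c^\infty((0,b);\RR^d)$, and let $E$ be their span.
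\end{proof}

\end{document}
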